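# Exponential forgetting in every finite hidden Markov model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Birch proved in 1962 that the finite-block approximations to the entropy rate of a hidden Markov model converge exponentially when all transition probabilities are positive. We prove this for every finite hidden Markov model, with no hypothesis and with an explicit rate. The proof rests on an inequality for areas of planar convex bodies. The same inequality puts approximation of the total variation distance between hidden Markov models on infinite words in PSPACE, and gives the optimal belief contraction rate for observable POMDPs. It also shows that every stable finite-dimensional filter, classical or quantum, is exponentially stable.

## 1. Setting and results

### 1.1 Setting

Let $V$ be a real vector space of dimension $D<\infty$. Let $K$ be a closed convex cone spanning $V$, and let $u$ be a linear functional that is strictly positive on $K\setminus\{0\}$. The *states* form the compact set $S=\{x\in K:u(x)=1\}$. Write $x\le y$ if $y-x\in K$. We use the norm
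$$\|v\|=\min\{u(v_+)+u(v_-):\ v=v_+-v_-,\ v_\pm\in K\}.$$
It satisfies $|u(v)|\le\|v\|$, with equality on $K$. Fix a state $\eta$ in the interior of $K$, and $M$ such that $x\le M\eta$ for all $x\in S$.

In the *classical* case, $V=\mathbb R^d$ with the $\ell^1$ norm. In the *quantum* case, $V$ consists of the Hermitian $d\times d$ matrices with the trace norm. In both cases we take $\eta$ to be the uniform state and $M=d$.

An *instrument* is a measurable family of linear maps $T_a:V\to V$, indexed by a σ-finite standard Borel measure space $(\Xi,\nu)$, such that $T_aK\subset K$ and $\int u(T_av)\,d\nu=u(v)$. For a word $w=(a_1,\dots,a_n)$, a vector $v$ and a state $x$, put
$$T_w=T_{a_n}\cdots T_{a_1},\qquad p_v(w)=u(T_wv),\qquad x_w=T_wx/p_x(w),$$
with $x_w=\eta$ if $p_x(w)=0$. Integrals over words are taken with respect to $\nu^{\otimes n}$.

The densities $p_x$ define the law $P_x$ of the outputs $X_1,X_2,\dots$. The *filter* started at $x$ is $x_n=x_{(X_1,\dots,X_n)}$. The mean evolution is $\Phi=\int T_a\,d\nu$. Logarithms are natural.

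A hidden Markov model (HMM) with hidden chain $Z_t$ is the classical case, with
$$T_a(j,i)=\Pr(Z_t=j,\ X_t=a\mid Z_{t-1}=i).$$
This includes state-emitting models and functions of Markov chains. Quantum trajectories, with perfect or imperfect measurement, are covered by the quantum case.

### 1.2 The main theorem

For a stationary HMM with finite alphabet and entropy rate $\bar H$, Birch's bounds [Bi] are
$$H(X_{n+1}\mid X_1^n,Z_0)\le \bar H\le H(X_{n+1}\mid X_1^n).$$
Birch proved exponential convergence for strictly positive transition matrices. Later work covered positive emissions (Pfister) and unifilar models (Travers and Crutchfield). Travers [Tr], who surveys these results, proved it for path-mergeable models and recorded that no general rate had been established for all finite HMMs.

Related results on conditional mutual information assume positivity or a two-state hidden chain [CKB, Go]. Bounds that are uniform over all models are only polynomial [SKLV], so an exponential rate must depend on the model. To my knowledge, the general case has remained open.

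Let $N$ be the subspace of all $v$ such that $p_v=0$ almost everywhere on $\Xi^n$ for every $n\ge0$. Define
$$\gamma_*=\inf_{u(v)=0,\ v\notin N}\frac{\int_{\Xi^D}|p_v|}{\operatorname{dist}(v,N)},\qquad \rho_n=\exp\Big(-\frac{\gamma_*^2}{48}\Big\lfloor \frac nD\Big\rfloor\Big),$$
with $\gamma_*=1$ if there is no such $v$.

**Theorem 1.** *Every instrument has $\gamma_*>0$. Let $U$ be a random variable such that, given $U$, the outputs have law $P_{\xi(U)}$ for a state $\xi(U)$. Then*
$$I(U;X_{n+1}^\infty\mid X_1^n)\le\sqrt M\,\rho_n .$$
*In particular, every stationary HMM with $d$ hidden states and a finite alphabet satisfies*
$$H(X_{n+1}\mid X_1^n)-H(X_{n+1}\mid X_1^n,Z_0)\le\sqrt d\,\rho_n .$$
*If all its entries $T_a(j,i)$ are multiples of $1/q$, then $\gamma_*\ge d^{-1}q^{-d^2}$.*

Taking $U$ to be a block of earlier outputs gives, for every initial state and every $m$,
$$I(X_1^m;X_{m+n+1}^\infty\mid X_{m+1}^{m+n})\le\sqrt M\,\rho_n.$$
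Thus conditional mutual information decays exponentially in every hidden Markov process and every repeated-measurement record with finite-dimensional memory. Irreducibility is not needed.

### 1.3 Further results

**Distance between HMMs.** Chen and Kiefer [CK] showed that the total variation distance between two HMMs on infinite words can be approximated, but gave no complexity bound. Kiefer [Ki] obtained a PSPACE algorithm for models that terminate and so emit finite words. We remove that restriction.

**Theorem 2.** *Given two finite HMMs with rational parameters and initial laws, and $\varepsilon>0$ in binary, the total variation distance between their laws on infinite words can be computed to within $\varepsilon$ in polynomial space.*

**Belief contraction.** An instrument is *$\gamma$-observable* if $\int_\Xi|p_v|\ge\gamma\|v\|$ whenever $u(v)=0$. A partially observable Markov decision process (POMDP) is $\gamma$-observable if each of its observation instruments $T_a=\operatorname{diag}(\Pr(a\mid\cdot))$ is.

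Golowich, Moitra and Rohatgi [GMR] proved two bounds on the time a $\gamma$-observable POMDP with $d$ states needs to forget its prior to accuracy $\varepsilon$. They are $O(\gamma^{-4}\log(d/\varepsilon))$ and $O(\gamma^{-2}\log^2(d/\varepsilon))$. We improve both to $O(\gamma^{-2}\log(d/\varepsilon))$.

**Theorem 3.** *In a $\gamma$-observable POMDP with $d$ states, for every policy and every prior $x$,*
$$\mathbb E_x\|x_t-\eta_t\|_1\le2\sqrt d\,e^{-\gamma^2t/48}.$$
*In a two-state example the left side is at least $(1-\gamma^2)^t$. With $k$ actions, horizon $\tau$, and rewards in $[0,1]$ determined by the observations, an $\varepsilon$-optimal policy can be found in*
$$\operatorname{poly}(d,\tau)\,(k|\Xi|)^{O(\gamma^{-2}\log(d\tau/\varepsilon))}$$
*arithmetic operations.*

**Filter stability.** Blackwell [Bl] asked when the filter has a unique invariant law. The qualitative classical answer is due to Kaijser, Kochman–Reeds and Chigansky–van Handel [Ka, KR, CvH]. Exponential stability is known under mixing, nondegeneracy or observability assumptions (see [AZ, GMR, Me]). It is also known for purifying perfect quantum measurements [BFPP, BAGG], where a spectral gap is available [BHP].

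For irreducible imperfect measurements, Amini, Benoist, Bompais and Pellegrini [ABBP] characterized stability and deduced uniqueness of the invariant law. They note that they obtain no rate for either.

Let $\mathcal G$ be the set of two-dimensional subspaces of $V$ that contain a state. Call $F\in\mathcal G$ a *dark plane* if, for every $n$ and almost every $w\in\Xi^n$, the restriction $T_w|_F$ is a scalar multiple, possibly zero, of an isometry. This is an analogue of the dark subspaces of Maassen and Kümmerer [MK].

**Theorem 4.** *For an arbitrary instrument, the following are equivalent.*

*(a) $\mathbb E_x\|x_n-\eta_n\|\to0$ for every state $x$.*

*(b) There is no dark plane.*

*(c) There are $C<\infty$ and $\theta<1$ such that $\mathbb E_x\|x_n-y_n\|\le C\sqrt c\,\theta^n$ for all states $x,y$ with $x\le cy$.*

Let $\Pi f(x)=\mathbb E_xf(x_1)$ be the transition operator of the filter. Put $[f]=\sup_{x\neq y}|f(x)-f(y)|/\|x-y\|^{1/2}$ and $\|f\|_{1/2}=\|f\|_\infty+[f]$.

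**Theorem 5.** *Suppose $\Phi$ has a unique fixed state $x_*$.*

*(i) If there is no dark plane, then $\Pi$ has a unique invariant law $\mu$. If also $\Phi^nx\to x_*$ for all states $x$, then for some $C<\infty$ and $\theta<1$,*
$$\|\Pi^nf-\mu(f)\|_{1/2}\le C\theta^n\|f\|_{1/2}.$$

*(ii) If $x_*$ is in the interior of $K$ and $\Pi$ has a unique invariant law, then there is no dark plane.*

### 1.4 Method and credit

Our argument resembles that of Hafouta and Pathirana [HP]. In their work each step is non-expansive on posterior laws, and a block of steps contracts when the posterior laws have a common Doeblin component. Their "common posterior criterion" obtains this component from words for which $T_w$ has rank one. Barycenters then connect posterior laws to $\Phi$.

A general HMM has no rank-one words, and its posterior laws can be mutually singular at all times. We let each word contribute a fraction of its probability, according to how nearly it collapses a given plane to a line. The resulting Doeblin mass contracts an area instead of a total variation distance.

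Taking the square root of an area follows the use of exterior squares for perfect measurements in [BFPP]. The geometric step is the classical Frobenius–Bonnesen refinement of Minkowski's inequality (see [Sc]). Factoring out $N$ is standard in automata theory and filtering; compare [vH].

## 2. The area inequality

Take an optimal decomposition $v=v_+-v_-$. Then
$$\|T_av\|\le u\big(T_a(v_++v_-)\big),\qquad\text{so}\qquad\int\|T_av\|\,d\nu\le\|v\|.\tag{1}$$

For $x,y\in V$, define
$$B(x,y)=\{(\varphi(x),\varphi(y)):\varphi\in V^*,\ \|\varphi\|\le1\},\qquad A(x,y)=\tfrac14|B(x,y)|,$$
where $|\cdot|$ denotes area. The set $B(x,y)$ is compact, convex and origin-symmetric. Its support function is $(\alpha,\beta)\mapsto\|\alpha x+\beta y\|$.

We have $A(x,y)>0$ exactly when $x,y$ are linearly independent. A linear change of the pair $(x,y)$ multiplies $A$ by the absolute value of its determinant.

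For states $x,y$,
$$\tfrac12\|x-y\|\le A(x,y)\le\min\{1,\|x-y\|\}.\tag{2}$$
For the lower bound, $B(x,y)$ contains $\pm(1,1)$ and a pair of points $\pm(s,t)$ with $s-t=\|x-y\|$. Their convex hull has area $2\|x-y\|$. For the upper bound, every $(s,t)\in B(x,y)$ satisfies $|s|,|t|\le1$ and $|s-t|\le\|x-y\|$.

For $F\in\mathcal G$ with any basis $x,y$, define
$$r_F(T)=\min_{v\in F,\ \|v\|=1}\|Tv\|,\qquad R(F)=\int r_F(T_a)\,d\nu,\qquad s(F)=\int\sqrt{\frac{A(T_ax,T_ay)}{A(x,y)}}\,d\nu .$$
By (1), $R(F)\le1$.

The number $1-R(F)$ is our Doeblin mass. For a state $x\in F$ it equals $\int(p_x(a)-r_F(T_a))\,d\nu$. The integrand is nonnegative, and an outcome of rank one contributes its entire probability.

**Lemma 6.** $s(F)^2\le1-(1-R(F))^2$.

*Proof.* We use the standard properties of mixed area [Sc, §5.1]. For a planar convex body $B$ and a compact convex set $C$ with support function $h_C$,
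$$|C+rB|=|C|+2rW(C,B)+r^2|B|,\qquad W(C,B)=\tfrac12\int h_C\,d\sigma_B .$$
Here $\sigma_B$ is a positive measure on the unit circle, and $W(B,B)=|B|$.

Put $B=B(x,y)$, $B_a=B(T_ax,T_ay)$, $r_a=r_F(T_a)$ and $m_a=W(B_a,B)/|B|$. By (1), $\int h_{B_a}\,d\nu\le h_B$, so Tonelli's theorem gives $\int m_a\,d\nu\le1$. Also $r_a=\min h_{B_a}/h_B$, so $m_a\ge r_a$.

Suppose $r_a>0$, and choose a direction attaining this minimum. The symmetric bodies $B_a$ and $r_aB$ have the same projection onto that direction. Above each point of this projection, the section of $(B_a+r_aB)/2$ contains the average of the sections of $B_a$ and $r_aB$. Integrating lengths gives
$$\tfrac14|B_a+r_aB|\ge\tfrac12\big(|B_a|+r_a^2|B|\big).$$
Expanding the left side yields
$$|B_a|/|B|\le r_a(2m_a-r_a).$$
This also holds when $r_a=0$, since then $|B_a|=0$. By Cauchy–Schwarz,
$$s(F)^2\le\int r_a\,d\nu\int(2m_a-r_a)\,d\nu\le R(F)\,(2-R(F)).\qquad\blacksquare$$

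Let $\kappa=\sup_{F\in\mathcal G}s(F)$, with $\kappa=0$ if $\mathcal G$ is empty. Lemma 6 shows that $\kappa\le1$ for every instrument. For $x\in K$ and $y\in V$,
$$\int\sqrt{A(T_ax,T_ay)}\,d\nu\le\kappa\sqrt{A(x,y)};\tag{3}$$
both sides vanish if $x,y$ are dependent.

Since $T_ax\in K$, inequality (3) can be iterated. Write $R_n,s_n,\kappa_n$ for the quantities belonging to the block instrument $(T_w)_{w\in\Xi^n}$. Then
$$s_{n+m}(F)\le\kappa_m\,s_n(F),\qquad\kappa_{n+m}\le\kappa_n\kappa_m,\qquad\kappa_n\le1.\tag{4}$$

For states $x,y$ we have $A(T_wx,T_wy)=p_x(w)p_y(w)A(x_w,y_w)$. Hence (2) and (3) give
$$\int_{\Xi^n}\sqrt{p_xp_y\|x_w-y_w\|}\le\sqrt2\,\kappa_n\min\{1,\|x-y\|\}^{1/2}.\tag{5}$$
If $x\le cy$, then $p_x\le\sqrt{c\,p_xp_y}$. Since states are at distance at most 2,
$$\mathbb E_x\|x_n-y_n\|^{1/2}\le\sqrt{2c}\,\kappa_n,\qquad\mathbb E_x\|x_n-y_n\|\le2\sqrt c\,\kappa_n.\tag{6}$$

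The iteration of (3) also works when each instrument is chosen as a function of the earlier outputs. If all the available instruments have coefficient at most $\kappa$, then (5) and (6) hold with $\kappa^n$ in place of $\kappa_n$.

## 3. Observability gives Doeblin mass

**Lemma 7.** *A $\gamma$-observable instrument satisfies $1-R(F)\ge\gamma(\sqrt2-1)/2$ for every $F\in\mathcal G$. Consequently $\kappa\le e^{-\gamma^2/48}$.*

*Proof.* For each nonzero $v\in F$, fix an optimal decomposition and define the state $\hat v=(v_++v_-)/\|v\|$. This state need not lie in $F$. By (1), $r_F(T_a)\le p_{\hat v}(a)$. So for nonzero $v,v'\in F$,
$$R(F)\le\int\min(p_{\hat v},p_{\hat v'})=1-\frac12\int|p_{\hat v}-p_{\hat v'}|\le1-\frac\gamma2\|\hat v-\hat v'\|.$$
It remains to find a pair with $\|\hat v-\hat v'\|\ge\sqrt2-1$.

Take a state $x\in F$, so that $\hat x=x$. Take $z\in F$ with $u(z)=0$ and $\|z\|=1$, and a functional $\varphi$ of norm one with $\varphi(z)=1$. After changing the signs of both $z$ and $\varphi$ if necessary, we have $\varphi(x)\ge0$.

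Since $u(z_\pm)=\frac12$ and $\varphi(z)=1$, we must have $\varphi(z_\pm)=\pm\frac12$. Thus $\varphi(\hat z)=0$.

Let $t=\|x-\hat z\|$. If $t\ge\sqrt2-1$, use the pair $x,z$. Otherwise consider
$$v=x+z=2z_++(x-\hat z).$$
Here $\|v\|\le1+t$ and $u(v)=1$, so $2u(v_-)=\|v\|-1\le t$. It follows that
$$\varphi(v_++v_-)=\varphi(v)+2\varphi(v_-)\ge1-t,$$
and therefore
$$\|\hat v-\hat z\|\ge\varphi(\hat v)\ge\frac{1-t}{1+t}\ge\sqrt2-1.$$

Finally, $(\sqrt2-1)^2/4>1/24$, so Lemma 6 gives $\kappa^2\le1-\gamma^2/24\le e^{-\gamma^2/24}$. ∎

**Proof of Theorem 3.** A step of the POMDP consists of a transition and an observation. The transition is an instrument with one outcome, so its coefficient is at most 1. The observation has coefficient at most $e^{-\gamma^2/48}$ by Lemma 7. Condition on any internal randomness of the policy. The adaptive form of (6), with $x\le d\eta$, gives the upper bound.

For the lower bound we use the example from [GMR]. The hidden state is a constant sign, and each observation reports it correctly with probability $(1+\gamma)/2$. This model is $\gamma$-observable. Let $p_\pm$ be the two output laws on words of length $t$, and let $x$ be the point mass at $+$. By Cauchy–Schwarz,
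$$\mathbb E_x\|x_t-\eta_t\|_1=\sum_w\frac{2p_+p_-}{p_++p_-}\ge\Big(\sum_w\sqrt{p_+p_-}\Big)^2=(1-\gamma^2)^t.$$

For planning we use the finite-window scheme of [GMR], with
$$t=\lceil48\gamma^{-2}\log(2\sqrt d\,\tau^2/\varepsilon)\rceil.$$
Define a surrogate process that draws each observation from the prediction of the filter started at $\eta$ exactly $t$ steps earlier. During the first $t$ steps it uses the true filter. The surrogate is a Markov decision process whose state is the last $t$ action–observation pairs. Dynamic programming solves it in the stated time.

Fix any policy, and couple the true and surrogate processes step by step. Apply the upper bound conditionally on the history before each window. The probability that the two processes ever differ is then at most $\tau\sqrt d\,e^{-\gamma^2t/48}$. Total rewards lie in $[0,\tau]$, so the two values differ by at most $\varepsilon/2$. An optimal surrogate policy is therefore $\varepsilon$-optimal. ∎

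## 4. Arbitrary models

**Proof of Theorem 1.**

*Step 1: the quotient is observable.* Let $N_n$ be the subspace of all $v$ with $p_v=0$ almost everywhere on $\Xi^n$. Then $N_0=\ker u$, and integrating out the last letter gives $N_{n+1}\subset N_n$. By Fubini's theorem,
$$N_{n+1}=\{v:T_av\in N_n\text{ for almost every }a\}.$$
So the sequence is constant once two consecutive terms agree. Counting dimensions gives $N_D=N$. Applying the displayed identity to a basis of $N$ and discarding a null set of letters, we may assume $T_aN\subset N$ for every $a$.

The functional $u$ and the maps $T_a$ now descend to $V/N$. The image of $K$ is the cone over the image of $S$, which is compact and lies in $\{u=1\}$. Hence the quotient satisfies the assumptions of §1.1. Its norm is $\operatorname{dist}(v,N)$, its output laws are unchanged, and the relation $x\le M\eta$ is preserved.

Since $N_D=N$, the map $v\mapsto\int_{\Xi^D}|p_v|$ is a norm on the finite-dimensional space $V/N$. This proves $\gamma_*>0$.

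On the quotient, the block instrument of length $D$ is $\gamma_*$-observable. By Lemma 7 and (4),
$$\kappa_n\le\rho_n\quad\text{for the quotient instrument}.\tag{7}$$

*Step 2: relative entropy.* If probability densities satisfy $f\le cg$, then by Jensen's inequality
$$\mathrm{KL}(f\|g)\le\log\Big(1+\int\frac fg(f-g)\Big)\le\log\big(1+c\,\mathrm{TV}(f,g)\big)\le\sqrt{c\,\mathrm{TV}(f,g)}.$$

Work in the quotient, and let $P_x^m$ be the law of $m$ outputs from $x$. If $p_x(w)>0$, then $x_w\le(Mp_\eta(w)/p_x(w))\,\eta_w$. By (1), $\mathrm{TV}(P^m_{x_w},P^m_{\eta_w})\le\frac12\|x_w-\eta_w\|$. Therefore (5) and (7) give, for every state $x$ and every $m$,
$$\mathbb E_x\,\mathrm{KL}(P^m_{x_n}\|P^m_{\eta_n})\le\sqrt{\frac M2}\int_{\Xi^n}\sqrt{p_xp_\eta\|x_w-\eta_w\|}\le\sqrt M\,\rho_n .$$

For any probability kernel $Q$ one has
$$I(U;Y\mid X)\le\mathbb E\,\mathrm{KL}\big(P_{Y\mid U,X}\,\|\,Q(\cdot\mid X)\big).$$
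Take $X=X_1^n$, $Y=X_{n+1}^{n+m}$ and $Q(\cdot\mid w)=P^m_{\eta_w}$, and let $m\to\infty$. This proves the information bound.

The gap between Birch's two bounds equals $I(Z_0;X_{n+1}\mid X_1^n)$. The second assertion follows by taking $U=Z_0$.

*Step 3: rational models.* The row vectors $uT_w$ with $|w|=d$ have common kernel $N$. Choose a basis among them, forming a $k\times d$ matrix $G$ with $k\le d$. Choose $k$ columns that form an invertible submatrix $G_0$.

The entries of $G_0$ are multiples of $q^{-d}$, so $|\det G_0|\ge q^{-d^2}$. Each column has $\ell^1$ norm at most 1, because its entries are probabilities of distinct words of the same length. By Hadamard's inequality, all cofactors have modulus at most 1. Thus $\|G_0^{-1}\|_{1\to1}\le dq^{d^2}$.

Given $v$, let $v'$ be supported on the chosen columns with $Gv'=Gv$. Then $v-v'\in N$, and
$$\operatorname{dist}(v,N)\le\|v'\|_1\le dq^{d^2}\|Gv\|_1\le dq^{d^2}\sum_{|w|=d}|p_v(w)|.\qquad\blacksquare$$

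**Proof of Theorem 2.** We reduce to the following theorem of Kiefer [Ki, §4.3]. Consider a rational labelled Markov chain with end-of-word probabilities, which can terminate from every state. Given two initial laws and $\varepsilon$ in binary, the total variation distance between the induced laws on finite words can be computed to within $\varepsilon$ in PSPACE.

Assume $\varepsilon<1$. Take the disjoint union of our two models. This is one HMM with $d$ states and two initial laws $x,x'$. Let $q$ be the product of the denominators of its entries. Put $y=(x+x')/2$ and
$$\Delta_n=\frac12\sum_{|w|=n}|p_x-p_{x'}|=\sum_{|w|=n}|p_x-p_y|.$$
These numbers increase to the required distance $\Delta$.

We have $T_w(x-y)=p_x(w)(x_w-y_w)+(p_x(w)-p_y(w))\,y_w$ and $x\le2y$. Using (1), (6) and (7) in the quotient,
$$\Delta\le\sum_{|w|=n}\|T_w(x-y)\|\le\Delta_n+2\sqrt2\,\rho_n .$$

Let $j$ be the least integer with $2^{-j}\le\varepsilon/12$, and set
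$$n_0=48j\,d^3q^{2d^2},\qquad\lambda=\frac{\varepsilon}{4n_0}.$$
Both numbers can be computed in binary in polynomial time. The bound on $\gamma_*$ gives $\rho_{n_0}\le e^{-j}$, so $\Delta-\Delta_n\le\varepsilon/4$ for $n\ge n_0$.

Now replace $T_a$ by $(1-\lambda)T_a$, and give every state end-of-word probability $\lambda$. The distance between the resulting laws on finite words is
$$\Delta^{(\lambda)}=\sum_{n\ge0}\lambda(1-\lambda)^n\Delta_n .$$
Thus $0\le\Delta-\Delta^{(\lambda)}\le\lambda n_0+\varepsilon/4=\varepsilon/2$. Apply Kiefer's theorem with error $\varepsilon/2$. ∎

## 5. Stability and invariant laws

In this section we work in $V$ itself, not in the quotient.

**Proof of Theorem 4.** First, a plane $F\in\mathcal G$ is dark if and only if $R_n(F)=1$ for all $n$.

Indeed, if $F$ is dark and $x\in F$ is a state, then $r_F(T_w)=p_x(w)$ almost everywhere, so $R_n(F)=1$. Conversely, suppose $R_n(F)=1$. For each unit vector $v\in F$, inequality (1) forces $\|T_wv\|=r_F(T_w)$ almost everywhere. A countable dense set of unit vectors shows that $T_w|_F$ is a multiple of an isometry for almost every $w$.

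*(b) implies (c).* The set $\mathcal G$ is compact, since $S$ is compact. Each $R_n$ is continuous on $\mathcal G$ by dominated convergence, because $\|T_w\|_{\rm op}$ is integrable by (1).

For each $F$ there is an $n$ with $R_n(F)<1$. By Lemma 6, $s_n$ is bounded away from 1 on a neighbourhood of $F$. Take a finite subcover, and let $L$ be the largest $n$ that occurs. By (4), $\kappa_L<1$ and
$$\kappa_n\le\kappa_L^{\lfloor n/L\rfloor}.\tag{8}$$
Now (6) gives (c).

*(c) implies (a)* by taking $y=\eta$.

*(a) implies (b).* Let $x^1,\dots,x^D$ be states forming a basis of $V$. We use only the weaker assumption
$$\liminf_{n\to\infty}\sum_i\mathbb E_{x^i}\|x^i_n-\eta_n\|=0.\tag{9}$$
The map $Q_wv=p_v(w)\eta_w$ has rank at most one. Every plane therefore contains a unit vector in its kernel, so $r_F(T_w)\le\|T_w-Q_w\|_{\rm op}$. With a constant $C$ depending only on the basis,
$$R_n(F)\le C\sum_i\int\|(T_w-Q_w)x^i\|=C\sum_i\mathbb E_{x^i}\|x^i_n-\eta_n\|.$$
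By (9), this is less than 1 for some $n$. Hence no plane is dark. ∎

**Proof of Theorem 5.** For states $x,y$,
$$|p_xf(x_w)-p_yf(y_w)|\le\|f\|_\infty|p_x-p_y|+[f]\sqrt{p_xp_y\|x_w-y_w\|}.$$
Integrating and using (1) and (5), we obtain
$$[\Pi^nf]\le\sqrt2\,\big(\|f\|_\infty+\kappa_n[f]\big).\tag{10}$$
Hölder functions are dense in $C(S)$, so $\Pi$ is Feller. Since $S$ is compact, an invariant law exists.

*(i)* We use barycenters, as in [HP, BFPP]. For a law $\alpha$ on $S$, write $b(\alpha)=\int x\,d\alpha$. Since $p_x(a)x_a=T_ax$, we have $b(\alpha\Pi)=\Phi b(\alpha)$.

The functional $\ell_n(v)=\int_{\Xi^n}f(\eta_w)p_v(w)$ is linear and has norm at most $\|f\|_\infty$. By (6),
$$|\Pi^nf(x)-\ell_n(x)|\le\sqrt{2M}\,\kappa_n[f].$$
Hence, for any laws $\alpha,\beta$ on $S$,
$$|\alpha\Pi^nf-\beta\Pi^nf|\le\|f\|_\infty\|b(\alpha)-b(\beta)\|+2\sqrt{2M}\,\kappa_n[f].\tag{11}$$
Every invariant law has barycenter $x_*$. Uniqueness follows from (8) and (11).

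Suppose $\Phi^nx\to x_*$ for all states $x$. In finite dimension this convergence is exponential and uniform in $x$. Apply (11) with $\alpha=\delta_x\Pi^n$ and $\beta=\mu$. For $g=\Pi^{2n}f-\mu(f)$, this gives
$$\|g\|_\infty\le C\theta^n\|f\|_{1/2}$$
with some $\theta<1$. By (10), $[g]\le\sqrt2\|f\|_{1/2}$.

Now apply (10) to $g$ at times $n$, $n+1$ and $n+2$, and use (8). This gives exponential decay of $\|\Pi^mf-\mu(f)\|_{1/2}$ for $m=3n,\,3n+1,\,3n+2$, as required.

*(ii)* We use a convexity argument in the spirit of [CvH]. Take $\eta=x_*$. Given a state $x$, write $\eta=tx+(1-t)x'$ with $0<t<1$ and $x'\in S$. For every word,
$$p_\eta=tp_x+(1-t)p_{x'},\qquad p_\eta\,\eta_w=tp_x\,x_w+(1-t)p_{x'}\,x'_w .$$
Let $f=|\cdot|_2^2$ for a Euclidean norm on $V$. The variance identity gives
$$t\,\mathbb E_x|x_n-\eta_n|_2^2\le t\,\Pi^nf(x)+(1-t)\,\Pi^nf(x')-\Pi^nf(\eta).$$

The operator $\Pi$ is Feller on a compact space and has a unique invariant law $\mu$. So the Cesàro averages of $\Pi^nf$ converge pointwise to $\mu(f)$, and those of the right side tend to zero. Summing over a basis of states gives (9), which excludes dark planes. ∎

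**Corollary 8.** *Let $\Xi$ be finite, with counting measure. Suppose $\Phi$ has a unique fixed state, lying in the interior of $K$. Suppose also that some sequence $T_{w_k}/\|T_{w_k}\|_{\rm op}$ converges to a map $Q$ of rank one. Then there is no dark plane.*

These are the hypotheses used by Kochman–Reeds [KR] in the classical case and by [ABBP] in the quantum case. Under them the filter is therefore exponentially stable. If $\Phi$ is aperiodic, the filter also converges exponentially to its invariant law, with a spectral gap.

*Proof.* Let $F$ be a dark plane containing a state $x$. For every word $w$, the map $QT_w|_F$ is a limit of multiples of isometries and has rank at most one. It is therefore zero. Summing over words of length $n$ gives $Q\Phi^nx=0$.

The Cesàro averages of $\Phi^nx$ converge to $x_*$, so $Qx_*=0$. A positive map that vanishes at an interior point of $K$ is zero. This contradicts $\operatorname{rank}Q=1$. ∎
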